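\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tH}{\widetilde{\HH}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
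\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Imag}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\title[Exceptional bundles on prime Fano threefolds]{Exceptional bundles on prime Fano threefolds\\ of genus 7, 9 and 10}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the exceptional sheaves on every smooth prime Fano threefold of genus $7$, $9$ or $10$. All of them are obtained from the structure sheaf and the Mukai bundle by mutations and twists. No assumption is made on their rank, cohomology, or restrictions.

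The proof follows an exceptional bundle along a pencil of anticanonical K3 surfaces. It uses Bridgeland stability on the fibers, modules over orders on the projective line, and a positivity property of Chern classes that comes from a meromorphic Poincar\'e series of weight six.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex prime Fano threefold of genus $g$. Thus $H=-K_X$ is the ample generator of $\Pic(X)$, and $H^3=2g-2$. A coherent sheaf $E$ on $X$ is {\sf exceptional} if $\Ext^\bullet(E,E)=\CC$. Mukai's theorem, completely proved by Bayer, Kuznetsov and Macr\`i~\cite{BKM}, produces the exceptional bundles on which the description of $X$ and of its derived category rests. This paper is about the converse question: which other exceptional sheaves are there?

\subsection{The classification}

Assume $g\in\{7,9,10\}$ and let $U$ be the dual of the Mukai bundle, so that
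\[
(\rk U,\mathrm{c}_1(U))=(5,2H),\quad(3,H),\quad(2,H),
\]
respectively. The pair $(\cO_X,U)$ is exceptional, and its orthogonal complement is the derived category of a curve $B$ of genus $7$, $3$, $2$, respectively; see \cite{BKM,BKM2} and \cite[\S6]{Kuz}. New exceptional pairs are produced by {\sf rotation} and {\sf mutation}:
\[
(F,F')\mapsto(F',F(H)),\qquad (F,F')\mapsto(\mathrm{L}_FF',F),
\]
where $\mathrm{L}_FF'=\Cone(\Ext^\bullet(F,F')\otimes F\to F')[-1]$. A pair is {\sf constructible} if it is obtained from $(\cO_X,U)$ by these operations and their inverses. Constructible pairs consist of vector bundles (Lemma~\ref{lem:constr}).

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex prime Fano threefold of genus $7$, $9$ or $10$. Every exceptional sheaf $E$ on $X$ is a member of a constructible pair. Moreover:
\begin{enumerate}
\item there is a semiorthogonal decomposition $\Db(X)=\langle\Db(B),E,E'\rangle$, where $E'$ is an exceptional bundle;
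\item $\Ext^1(E,E(kH))=\Ext^2(E,E(kH))=0$ for all $k\in\ZZ$;
\item $E$ is determined up to isomorphism by its slope.
\end{enumerate}
\end{theorem}

\subsection{Spherical bundles in a pencil}

An exceptional sheaf on $X$ is locally free \cite[Theorem~2.2]{Pol}. Its restriction to a very general anticanonical K3 surface is spherical, so its Mukai vector $(r,dH,s)$ satisfies $rs=(g-1)d^2+1$. Every such vector with $r>0$ comes from a spherical bundle on the surface, and the problem is to decide which of these bundles extend to exceptional bundles on $X$.

We draw the vector as the point
\[
\frac dr+\frac{i}{r\sqrt{g-1}}
\]
of the upper half-plane and call this point a {\sf hole}. The central result is the following obstruction.

\begin{theorem}[cf.\ Theorem~\ref{thm:empty}]\label{thm:intro-empty}
In the setting of Theorem~\textup{\ref{thm:main}}, consider the hyperbolic triangle whose vertices are $\infty$ and the holes of $E(-H)$ and $E$. It contains no other hole.
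\end{theorem}

Two facts about a general anticanonical pencil go into its proof. The first is Theorem~\ref{thm:fibers}. It says that, for general $X$, the restriction of $E$ to \emph{every} member of the pencil is the stable bundle with the given Mukai vector. This is not automatic on members of higher Picard rank, which can carry unstable spherical bundles \cite[Theorem~3.4]{BKM}.

The second is Theorem~\ref{thm:positivity}, a lower bound for the degree of the bundle of morphisms between two families of spherical objects. We identify the relevant Chern numbers with periods of a Poincar\'e series and show that each term of the series contributes with the same sign.

\subsection{The argument for Theorem~\ref{thm:main}}

Suppose the triangle contains a hole. Then $E$ is destabilized along a large Bridgeland wall, and this gives a morphism $E\to K[1]$ to a family of spherical objects. We join $K$ to $E(-H)$ by a convex chain of holes. By the degree bound, the morphisms along the chain compose to a morphism $K\to E(-H)$ defined over the whole pencil. The result is a nonzero element of
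\[
\Ext^1(E,E(-H))=\Ext^2(E,E)^\vee,
\]
which is impossible. This proves Theorem~\ref{thm:intro-empty}.

An empty triangle gives many vanishing statements on the K3 surface. We use them, together with the three-dimensional Lazarsfeld construction of \cite[\S5.1]{BKM}, to find an exceptional bundle $F$ of smaller rank such that $(F,E)$ is an exceptional pair. By induction $F$ is constructible, and a computation with the Euler form identifies $E$.

\subsection{Further questions}

We expect the same classification in genus $6$, $8$ and $12$, but the proof here does not cover these cases. Lemma~\ref{lem:noextra} fails in genus $6$ and $8$, because of the special Mukai classes of \cite{BKM}. In genus $12$ the symmetry used in Lemma~\ref{lem:primitive} is not available. We also do not treat exceptional complexes.

\subsection{History of the problem}

Exceptional bundles on $\PP^2$ were classified by Dr\'ezet and Le Potier~\cite{DLP}, and the last step of our proof imitates their argument. Restriction to anticanonical K3 surfaces was used by Zube~\cite{Zub} and Polishchuk~\cite{Pol} to prove stability of exceptional bundles on Fano threefolds. Polishchuk also showed that $E$ is determined by its class when $\Ext^1(E,E(H))=0$, and asked to remove this assumption. Theorem~\ref{thm:main} does so for the threefolds considered here. Full exceptional collections on threefolds with $b_2=1$ and $b_3=0$ are studied in \cite{Pol,NV}. Those results do not address a single exceptional bundle.

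The closest earlier work is that of Liu~\cite{Liu}, who excludes exceptional bundles of degree $d$ and rank $2d^2+1$ on $\PP^3$ for $|d|\ge4$. The plan of comparing $E$ with a model family over a pencil is taken from there. So is the idea of comparing two bundles on one surface as rigid twisted forms over a pencil of curves. The hyperbolic picture of stability conditions is due to Kawatani~\cite{Kaw} and to Bayer and Bridgeland~\cite{BB}. The series in Section~\ref{sec:pos} is an elliptic Poincar\'e series of Petersson; see \cite{Ben}.

\subsection{Notation and conventions}

Throughout, $g\in\{7,9,10\}$ and $n=g-1$. We write $E(k)=E(kH)$. Let $N$ be the lattice of Mukai vectors $(r,d,s)$ with first Chern class $dH$. Put $V=N\otimes\RR$, $\pt=(0,0,1)$ and $\mu(r,d,s)=d/r$. The Euler form of a K3 surface restricts to
\[
\chi((r,d,s),(r',d',s'))=rs'+r's-2ndd'.
\]
The Euler form of $X$ is denoted by $\chi_X$. By Serre duality, for $S\in|H|$ we have $\chi(A|_S,A'|_S)=\chi_X(A,A')+\chi_X(A',A)$. For the same reason, an exceptional bundle is simple and rigid on every $S\in|H|$.

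A pencil in $|H|$ is {\sf good} if it is a Lefschetz pencil, its base curve $C$ is smooth and Brill--Noether general, and its very general member has Picard group $\ZZ H$. A very general pencil is good; see \cite{Laz} and \cite[Lemmas~5.2 and~5.4]{BKM}. Its total space is denoted by $p\colon\tX\to\PP^1$. Note that $\omega_{\tX/\PP^1}\cong p^*\cO(1)$.

\section{Spherical objects on anticanonical surfaces}\label{sec:k3}

In this section we attach a family of spherical objects to each hole. We then show that these families behave in the same way on all members of a good pencil.

\subsection{Holes}

We identify the set of rays in the cone $\{\chi(v,v)>0,\ r>0\}\subset V$ with the upper half-plane $\HH$ by
\[
v\mapsto\mu(v)+\tfrac ir\sqrt{\chi(v,v)/2n}.
\]
The ray of $\pt$ corresponds to $\infty$. A {\sf hole} is a vector $\delta\in N$ of rank $r_\delta>0$ with $\chi(\delta,\delta)=2$, or the corresponding point of $\HH$. Since $rs=nd^2+1$, a hole is determined by its slope. For holes at hyperbolic distance $L$ we have
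\begin{equation}\label{eq:chi}
\chi(\delta,\delta')=2\cosh L=\frac{r_\delta}{r_{\delta'}}+\frac{r_{\delta'}}{r_\delta}+nr_\delta r_{\delta'}(\mu(\delta)-\mu(\delta'))^2 .
\end{equation}
Modulo $n$ this integer has the form $u+u^{-1}$ for a unit $u$. As $n\in\{6,8,9\}$, it follows that
\begin{equation}\label{eq:cong}
\chi(\delta,\delta')\equiv\pm2\pmod n,\qquad\text{and so}\qquad\chi(\delta,\delta')\ge4\ \text{ if }\delta\ne\delta'.
\end{equation}

Let $\Delta(\delta,\delta')$ be the closed triangle with vertices $\delta,\delta',\infty$. It corresponds to the cone spanned by $\delta,\delta',\pt$. We call it {\sf empty} if it contains no holes besides its vertices.

The half-turn about $\delta$ is $s_\delta(v)=\chi(\delta,v)\delta-v$, and twisting by $H$ is the translation $t(\tau)=\tau+1$. Both preserve the set of holes. Both lie in the Fricke group $\Gamma=\Gamma_0^+(n)$, because $s_{(r,d,s)}(\tau)=(nd\tau-s)/(nr\tau-nd)$.

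Call a pair of holes $(\delta,\delta')$ {\sf fundamental} if $s_\delta s_{\delta'}t$ is parabolic and there are real numbers $\xi_0<\xi_1<\xi_2=\xi_0+1$ such that $\delta$ lies on the geodesic $\xi_0\xi_1$ and $\delta'$ lies on $\xi_1\xi_2$.

\begin{lemma}\label{lem:fund}
\begin{enumerate}
\item The holes of $\cO$ and $U$ form a fundamental pair.
\item If $(\delta,\delta')$ is fundamental, then the ideal quadrilateral $\infty\xi_0\xi_1\xi_2$ is a fundamental domain for $\Gamma$. Every hole lies in $\Gamma\delta\cup\Gamma\delta'$, and $\Delta(\delta,\delta')$ is empty.
\item The maps $(\delta,\delta')\mapsto(\delta',t\delta)$ and $(\delta,\delta')\mapsto(s_\delta\delta',\delta)$ and their inverses preserve fundamental pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $n=6,8,9$ take $(\xi_0,\xi_1,\xi_2)$ to be $(-\frac12,\frac13,\frac12)$, $(-\frac12,\frac14,\frac12)$, $(-\frac13,\frac13,\frac23)$. In each case $s_\delta s_{\delta'}t$ fixes $\xi_0$ with derivative $1$.

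(b) By Poincar\'e's polygon theorem, the quadrilateral is a fundamental domain for $\langle s_\delta,s_{\delta'},t\rangle$, and $\delta,\delta'$ are its only elliptic points. Its area is $2\pi$. This is also the covolume of $\Gamma$, since $\Gamma_0(n)$ has index $12$ in the modular group. So the two groups coincide. Finally, every hole is an elliptic point of $\Gamma$.

(c) Use the triples $(\xi_1,\xi_2,\xi_1+1)$ and $(\xi_0,s_\delta\xi_2,\xi_2)$. The inverse maps are mirror images of these.
\end{proof}

Let $\HH^\circ$ be the complement of the holes, and let $\tH$ be its universal cover. The points of $\HH^\circ$ that are not vertically below a hole form a simply connected set. We fix a lift of this set to $\tH$ and call it the {\sf base sheet}. A {\sf lifted hole} is a hole together with a homotopy class of paths to it from the base sheet. Unless another lift is specified, we use the vertical path from above. A lifted hole is {\sf visible} from $\tau\in\tH$ if a geodesic segment in $\tH$ joins $\tau$ to it. Two lifted holes are {\sf adjacent} if such a segment joins them.

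By Lemma~\ref{lem:fund}, $\Gamma\backslash\HH^\circ$ is a sphere with four punctures: two holes and two cusps. Its fundamental group $G$ acts on $\tH$. It is freely generated by the counterclockwise half-turns $T_\cO,T_U$ and by the lift $T$ of $t$ that preserves the base sheet. These are standard generators, and $T_\cO T_UT$ goes around the second cusp.

We also let $G$ act on perfect complexes on the universal divisor over $|H|$, and on its base changes. The elements $T_\cO,T_U$ act by relative spherical twists, and $T$ acts by $-\otimes\cO(1)$. If a lifted hole $\delta$ is the image under $f\in G$ of the hole of $F\in\{\cO,U\}$, we set
\[
\cE_\delta=f(F).
\]
This is a family of spherical objects, well defined up to shift and up to a line bundle on the base. The counterclockwise half-turn $T_\delta\in G$ about $\delta$ acts by the twist in $\cE_\delta$. We write $E_\delta$ for the pullback of $\cE_\delta$ to the surface under discussion.

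\subsection{Stability conditions}

For the rest of this section, $S$ is the minimal resolution of a member of a good pencil.

\begin{lemma}\label{lem:noextra}
Let $v$ be a spherical class on $S$, and let $v_N$ be its orthogonal projection to $V$. If $\chi(v_N,v_N)>0$, then $v\in N$.
\end{lemma}

\begin{proof}
Put $D=\mathrm{c}_1(v)$, $m=D\cdot H$ and $k=m^2/4n-D^2/2$. Then $k\ge0$ and $\chi(v_N,v_N)=2-2k$. We must exclude $0<k<1$.

Adding a multiple of $H$ to $D$, we may assume $0<m<2n$. Put $a=m/2n$. The integers
\[
q_1=\chi(\cO_S(D))=na^2+2-k,\qquad q_2=\chi(\cO_S(H-D))=n(1-a)^2+2-k
\]
are at least $2$, and
\[
q_1q_2>(1+na^2)(1+n(1-a)^2)=n+(na(1-a)-1)^2\ge g-1 .
\]
The surface $S$ contains a Brill--Noether general curve in $|H|$. Hence $q_1q_2\le h^0(D)h^0(H-D)\le g$ by \cite[Theorem~2.10(a)]{BKM}. Thus $q_1q_2=g$, so either $g=9$ and $q_1=q_2=3$, or $g=10$ and $\{q_1,q_2\}=\{2,5\}$. Since $m=n+q_1-q_2$, both cases give $k=1$.
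\end{proof}

Consider the central charge $Z_\tau(v)=-\chi(e^{\tau H},v)$. If $v$ is a spherical class of positive rank and $Z_\tau(v)\in\RR_{\le0}$, then $\chi(v_N,v_N)>0$. By the lemma, $v$ is then a hole, and $\tau$ lies on or vertically below it.

Assume first that the member of the pencil is smooth. By \cite[Lemma~6.2 and \S11]{Bri}, each $\tau$ in the base sheet defines a {\sf geometric} stability condition $\sigma_\tau$, meaning that the skyscraper sheaves are stable of phase $1$. No spherical class is killed by $Z_\tau$ for $\tau\in\HH^\circ$. So the covering theorem \cite[Theorem~1.1]{Bri} extends $\sigma_\tau=(Z_\tau,\cP_\tau)$ to all $\tau\in\tH$.

\begin{remark}\label{rem:node}
If $S$ resolves a node, with exceptional curve $R$, then $Z_\tau$ also kills the spherical classes $\pm(0,R,0)$. In this case we use the charge $Z_\tau(v)+z\,\mathrm{c}_1(v)\cdot R$ with $z\ne0$ small. We start from $z\in-i\RR_{>0}$, which corresponds to an ample class, and continue in $\log z$ as well as in $\tau$. Each assertion below involves finitely many objects and compact paths. It is made for all sufficiently small $z$ with $\Imag\log z$ in any given bounded set. The charges of classes in $N$ do not depend on $z$, so we omit $z$ from the notation.
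\end{remark}

Assign to a tangent vector of argument $\theta$ the {\sf phase} $\frac12+\frac\theta\pi$. Thus down, right and up have phases $0$, $\frac12$ and $1$. We have $Z_\tau(\delta)=-nr_\delta(\tau-\delta)(\tau-\bar\delta)$. Hence, modulo $2$, the phase of $Z_\tau(\delta)$ is the phase of the geodesic direction from $\tau$ to $\delta$.

Let $\phi(\tau)$ be the phase of the tangent vector along an oriented geodesic segment in $\tH$. Then $\Imag(e^{-i\pi\phi(\tau)}Z_\tau)$ is constant up to a positive factor; in the nodal case we let $z$ vary so that this remains true. A deformation with constant imaginary part preserves the hearts (see \cite{Bay}). Therefore
\begin{equation}\label{eq:wall}
\cP_\tau(\ge\phi(\tau))\ \text{ and }\ \cP_\tau(\phi(\tau))\ \text{ are constant along the segment.}
\end{equation}

\begin{proposition}\label{prop:visible}
If $\delta$ is visible from $\tau$, then $E_\delta$ is $\sigma_\tau$-stable.
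\end{proposition}

\begin{proof}
Let $F\in\{\cO,U\}$ and let $v$ be its hole. Take a small ball $\Omega$ of central charges around the charge at $v$, invariant under the reflection in $v$. By Lemma~\ref{lem:noextra}, the geometric stability conditions over $\Omega$ correspond to the complement of the slit $Z(v)/Z(\pt)\in\RR_{\ge0}$. Let $\widetilde\Omega$ be the lift of $\Omega\setminus v^\perp$ that meets the base sheet.

Apply \cite[Theorem~12.1]{Bri} at a general point $\sigma$ of the appropriate side of the slit. It gives a spherical bundle $A$ of class $v$ such that the stable factors of every $\cO_x$ are $A$ and $T_A(\cO_x)$. Thus $T_A^{-1}\sigma$ is geometric and lies over $\Omega$. It follows that $T_A$ preserves $\widetilde\Omega$.

Near the hole, the only classes of stable objects of small mass are $\pm v$, together with $\pm(0,R,0)$ in the nodal case. So $A$ remains stable as we go around the hole. Since $T_A(A)=A[-1]$, the twist $T_A$ acts on the $\sigma_\tau$ as the counterclockwise half-turn, up to rescaling the charge. By \eqref{eq:wall}, $A$ is stable wherever $v$ is visible.

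We claim that $A\cong F|_S$. This is clear for $F=\cO$, so let $F=U$. The only holes higher than $v$ are those of line bundles, and $\mu(v)(1-\mu(v))>1/n$. Hence $\Delta(v(-1),v)$ is empty. At a point of its lower side, $A$ and $A(-1)[1]$ are stable of the same phase, so $\Ext^1(A,A(-1))=0$. Thus $A|_C$ is simple.

The bundle $A$ deforms along the pencil, after a simultaneous resolution in the nodal case. On a very general nearby member it becomes $U$, because spherical bundles there are stable and determined by their classes \cite[\S3]{Muk}. So $A|_C$ is a simple limit of bundles isomorphic to $U|_C$. Comparing dimensions of orbits in a Quot scheme, we get $A|_C\cong U|_C$. By semicontinuity there is a nonzero map $U|_S\to A$. It does not vanish along $C$, since $\Hom(U|_C,U|_C(-k))=0$ for $k>0$. Hence it is an isomorphism on $C$. Its determinant is then a nonzero constant, which proves the claim.

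We have shown that $\tau\mapsto\sigma_\tau$ is $G$-equivariant up to rescaling. The proposition follows from the two cases just treated.
\end{proof}

\begin{corollary}\label{cor:basic}
\begin{enumerate}
\item For the vertical lift of $\delta$, a shift of $\cE_\delta$ is a vector bundle on $\tX$, and it is slope-stable on the smooth fibers. We always use this shift.
\item If $\delta,\delta'$ are adjacent, then $\Ext^\bullet(E_\delta,E_{\delta'})$ lies in a single degree. In particular, if $\Delta(\delta,\delta')$ is empty, then $\Ext^1(E_\delta,E_{\delta'})=\Ext^1(E_{\delta'},E_\delta)=0$.
\item If $\mu(\delta)<\mu(\delta')$ and both $\Delta(s_\delta\delta',\delta)$ and $\Delta(\delta,\delta')$ are empty, there is an exact sequence
\[
0\to E_{s_\delta\delta'}\to\Hom(E_\delta,E_{\delta'})\otimes E_\delta\to E_{\delta'}\to0 .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) At a point above $\delta$, a shift of $E_\delta$ is stable of phase $1$ for a geometric stability condition. It is a shifted bundle by \cite[Lemma~10.1]{Bri}, and stability in phase $1$ implies slope-stability.

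(b) At a point between the holes, suitable shifts of the two objects are nonisomorphic and stable of the same phase. Only $\Ext^1$ between these shifts can be nonzero. For bundles the resulting degree is even, since $\chi(\delta,\delta')>0$.

(c) The assumptions imply that $T_\delta$ takes the vertical lift of $\delta'$ to the vertical lift of $s_\delta\delta'$.
\end{proof}

\subsection{Crossing walls}

Let $\delta_-,\delta_+$ be adjacent lifted holes on a geodesic $\gamma$, with $\delta_-$ on the left, and let $\tau_0$ lie between them. The holes on $\gamma$ are equally spaced, because their set is invariant under the half-turns about its points. Choose the shifts so that $E_{\delta_-}[1]$ and $E_{\delta_+}$ have the same phase at $\tau_0$.

\begin{lemma}\label{lem:kron}
Let $\delta$ be a hole on $\gamma$. Let $\tau$ be above $\gamma$ and sufficiently close to $\tau_0$, and lift $\delta$ so that it is visible from $\tau$. Then a shift $Y$ of $E_\delta$ fits into a triangle
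\[
E_{\delta_+}^{\oplus b}\to Y\to E_{\delta_-}[1]^{\oplus a}.
\]
Here $a>b$ if $\delta$ is to the left of $\tau_0$, and $a<b$ otherwise. For $\tau$ below $\gamma$, the same holds with the outer terms exchanged.
\end{lemma}

\begin{proof}
Write $\pm\delta=b\delta_+-a\delta_-$ with $a,b\ge0$. Then $(a,b)$ is a real root of the Kronecker quiver with $\chi(\delta_-,\delta_+)$ arrows. The exceptional representation of this dimension defines an extension $Y$ as above. The subobjects of $Y$ of the same $\sigma_{\tau_0}$-phase are its subrepresentations. Above $\gamma$, the phase of $E_{\delta_+}$ is smaller than that of $E_{\delta_-}[1]$. The representation is stable,so $Y$ is $\sigma_\tau$-stable. Finally, a stable spherical object is determined up to shift by its class.
\end{proof}

\begin{proposition}\label{prop:nojump}
For every hole $e$, the dimension of $\Ext^1(E_e,E_e(-1))$ is the same on all members of a good pencil.
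\end{proposition}

\begin{proof}
The object $Y=T_e(E_e(1))$ is attached to a lifted hole. We claim that, for every $\tau$, each $\sigma_\tau$-stable factor of $Y$ is a shift of some $E_\delta$ with $\delta$ visible from $\tau$. This holds near the hole of $Y$. We show that the property is open and closed along a compact path. Bounded mass and the support property leave only finitely many classes of factors along the path. In the nodal case this bound is independent of $z$, since the factors have classes in $N$ as long as the claim holds.

Suppose the claim holds at points tending to $\tau_0$. A factor at those points either remains visible from $\tau_0$ or is covered by Lemma~\ref{lem:kron}. In both cases its stable factors at $\tau_0$ are visible. So the property is closed.

Suppose the claim holds at $\tau_0$. The factors of any one phase lie on one geodesic through $\tau_0$, so there are at most two of them up to isomorphism. The stable factors at a nearby point $\tau$ have classes in the corresponding spans. They are spherical because $Y$ is rigid \cite[\S2]{Huy}. Up to sign, their classes are therefore holes on these geodesics. If $\tau$ lies on the geodesic in question, nothing changes. Otherwise these finitely many holes are visible from $\tau$, and the factors are the corresponding $E_\delta$ by uniqueness. This proves the claim.

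Now take a general point $\tau$ high in the base sheet, at which $E_e$ and $E_e(1)$ are stable with phases $\phi<\phi'<\phi+1$. The Harder--Narasimhan factors of $Y$ are powers of shifted visible objects. By the triangle defining $Y$, the factor of phase $\phi$ is $\Ext^1(E_e,E_e(1))\otimes E_e$.

Each factor extends to nearby members of the pencil. For a step $Y'\to Y\to Y''$ of the filtration, Serre duality gives $\Ext^{\ge2}(Y'',Y')=0$, and the same holds for subquotients. So the extension classes extend too, and we obtain a filtered deformation of $Y$. By rigidity it agrees with the family $T_e(\cE_e(1))$. By Proposition~\ref{prop:visible}, it gives the Harder--Narasimhan filtration on nearby members. Hence $\dim\Ext^1(E_e,E_e(1))$ is locally constant. We conclude by Serre duality.
\end{proof}

\section{Restriction to special members}\label{sec:fibers}

In this section we compare an exceptional bundle with the family attached to its hole. We assume that $X$ is general in moduli, so that its Hilbert scheme of lines is a smooth irreducible curve of positive genus \cite[Theorem~4.2.7]{IP}. We also use that its Hilbert scheme of conics is a smooth irreducible irregular surface \cite[Theorem~1.1.1]{KPS}.

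\begin{theorem}\label{thm:fibers}
Let $X$ be general, and let $E$ be an exceptional bundle on $X$ with hole $e$. For a very general pencil, the pullback of $E$ to $\tX$ is isomorphic to $\cE_e$ up to a line bundle on $\PP^1$.
\end{theorem}

By rigidity, the members $S\in|H|$ with $E|_S\cong\cE_e|_S$ form an open set. This set contains the members of Picard rank one. It suffices to show that its complement contains no irreducible divisor. We call such a divisor {\sf bad}.

\subsection{Bad divisors}

\begin{lemma}\label{lem:notrational}
A general plane section of a bad divisor is not a rational curve.
\end{lemma}

\begin{proof}
Suppose that $D$ is bad and has rational plane sections. Then its normalization is a variety of minimal degree (see \cite{Fuj,EH}). So $D$ is one of the following:
\begin{itemize}
\item a hyperplane or a quadric;
\item the union of a family of codimension $2$ subspaces of $|H|$ parametrized by $\PP^1$;
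\item a cone over a projected Veronese surface.
\end{itemize}
The dual variety of such a hypersurface is degenerate, or is a quadric, or has dimension at most $2$. In particular it is not $X$. Hence a general $S\in D$ is smooth.

The bundle $E_e$ on $S$ is stable, and $E|_S$ is a different bundle of the same class. So $E|_S$ is not slope-semistable. Let $A$ be its maximal destabilizing subsheaf and $A'$ the quotient. Both are rigid by Mukai's lemma \cite[Corollary~2.8]{Muk}. We have $\Hom(A,A')=0$, and $\Hom(A',A)=0$ because $E|_S$ is simple. Thus $\chi(A,A')\le0$. If $\mathrm{c}_1(A)$ were proportional to $H$, both classes would lie in the positive cone of $V$, and $\chi(A,A')$ would be positive. So $\mathrm{c}_1(A)$ is not proportional to $H$.

Consider a pencil through $S$ contained in $D$, with base curve $C'$. The relative Harder--Narasimhan filtration defines $\mathrm{c}_1(A)$ on the generic member $S_\eta$ over $\CC(\PP^1)$. The class group of $S_\eta\setminus C'$ is generated by $H$, since this scheme is a localization of $X\setminus C'$. Therefore $C'$ is not integral.

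Curves $C_1+C_2\in|H|_S|$ with $h^0(C_1),h^0(C_2)\ge2$ form a locus of codimension at least $g/2>3$, because $h^0(C_1)h^0(C_2)\le g$. Curves containing a fixed curve have codimension greater than $3$ unless the fixed curve is planar. Since $X$ is cut out by quadrics and contains no planes, a planar curve is a line or a conic. Consequently, for every family of codimension at most $3$ of pencils through $S$ contained in $D$, the base curves share a line or a conic.

This excludes the hyperplane. If $D$ is a quadric, it shows that $D$ is swept out by subspaces of codimension $2$, so we are in the second case. In the second case each subspace consists of the hyperplanes containing a line of $X$. This gives a rational curve in the Hilbert scheme of lines, which is impossible.

In the third case, $D$ is swept out by subspaces of codimension $3$ parametrized by $\PP^2$. Each has a line or a conic in its base locus. The line would have to be constant, which is impossible because $D$ is a divisor. The conic determines the subspace, so the conics would form a rational surface. This is impossible as well.
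\end{proof}

\subsection{Modules over orders}

Let $\Lambda$ be a locally free sheaf of $\cO_{\PP^1}$-algebras of finite rank. By Tsen's theorem, its generic fiber modulo the radical is a product of matrix algebras over fields $\CC(\Sigma_i)$. Here the $\Sigma_i$ are smooth projective curves with finite maps $\nu_i\colon\Sigma_i\to\PP^1$. Let $\cM$ be a locally free right $\Lambda$-module of rank one. The reduced norms of its transition functions define line bundles $\Nrd_i(\cM)$ on $\Sigma_i$.

\begin{lemma}\label{lem:orders}
Assume $H^1(\Lambda)=0$. Then every $\Sigma_i$ is rational. If moreover $H^1(\cEnd_\Lambda\cM)=0$ and $\deg\Nrd_i(\cM)=0$ for all $i$, then $\cM\cong\Lambda$.
\end{lemma}

\begin{proof}
The reduced trace $\Lambda\to\nu_{i*}\cO_{\Sigma_i}$ is generically surjective, so $H^1(\cO_{\Sigma_i})=0$.

Choose a dense open set $O\subset\PP^1$ over which all $\nu_i$ are \'etale and $\Lambda$ surjects, with nilpotent kernel, onto a product of matrix algebras over the $\Sigma_i$. Take $k\gg0$ and a general map $\cM(-k)\to\Lambda$. By Bertini's theorem its reduced norms have only simple zeros, and these lie over distinct points of $O$. There are $m_i$ zeros on $\Sigma_i$, where $m_i$ depends only on $k$ and $\deg\Nrd_i(\cM)$.

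Thus $\cM(-k)$ is a right ideal of the following kind. It is specified by $m_i$ points on each $\Sigma_i$ and, for each of these points, a local generator whose reduced norms have exactly that simple zero. Only a jet of fixed order of the generator matters.

Such data form an irreducible variety. Indeed, for a fixed point the admissible jets are the preimage, under a linear surjection, of an irreducible set of matrix jets: one matrix has a simple zero of its determinant, and the others are invertible. This description is \'etale locally constant in the point.

Both $\cM(-k)$ and $\Lambda(-k)$ occur in this irreducible family of ideals. Neither has first order deformations, so each occurs over a nonempty open set. Hence they are isomorphic.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:fibers}}]
Let $D$ be a bad divisor and $\Pi\subset|H|$ a very general plane. By Lemma~\ref{lem:notrational}, no line of $\Pi$ lies in a bad divisor. A point $c\in\Pi^\vee$ is a pencil, with base curve $C_c$. A point $s\in\Pi$ gives a surface $S_s$ and a line $\ell_s\subset\Pi^\vee$, which is a pencil of curves on $S_s$.

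Let $A$ be a simple rigid bundle on $S_s$. The restriction sequence shows that the algebras $\End(A|_{C_c})$, $c\in\ell_s$, form the vector bundle
\begin{equation}\label{eq:Lambda}
\cO\oplus\bigl(\Ext^1(A,A(-1))\otimes\cO(-1)\bigr).
\end{equation}
In particular, the algebras $\End(E|_{C_c})$ form a locally free sheaf $\Lambda$ on $\Pi^\vee$, and $H^1(\Lambda|_{\ell_s})=0$ for all $s$.

Let $\Pi^\circ\subset\Pi$ be the open set where $\cE_e|_{S_s}$ is a bundle and the rank of \eqref{eq:Lambda} for this bundle takes its generic value. By Corollary~\ref{cor:basic} and Proposition~\ref{prop:nojump}, it contains a general point $s_0\in D\cap\Pi$.

Let $s\in\Pi^\circ$ and $c\in\ell_s$. Moving $s$ in the pencil $c$, we see that $(\cE_e|_{S_s})|_{C_c}$ is a limit of bundles isomorphic to $E|_{C_c}$. The two bundles have endomorphism algebras of the same dimension. Their orbits in a Quot scheme then have the same dimension, so the bundles are isomorphic. Hence the spaces
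\[
\Hom\bigl(E|_{C_c},(\cE_e|_{S_s})|_{C_c}\bigr)
\]
form a locally free $\Lambda$-module $\cM$ of rank one on the variety of such pairs $(s,c)$. It is trivial on $\ell_s$ exactly when $E|_{S_s}\cong\cE_e|_{S_s}$. Its endomorphism algebra on $\ell_s$ again has the form \eqref{eq:Lambda}.

For each simple factor of the semisimple quotient of $\Lambda\otimes\CC(\Pi^\vee)$, let $\nu\colon\Sigma\to\Pi^\vee$ be the normalization of $\Pi^\vee$ in its center. For all but finitely many $s$, the curves attached to $\Lambda|_{\ell_s}$ are the normalized components of the curves $\nu^{-1}(\ell_s)$.

Since $\cM|_{\ell_{s_0}}$ is nontrivial, Lemma~\ref{lem:orders} provides a surface $\Sigma$ such that $\Nrd(\cM)$ has nonzero degree on some component of $\nu^{-1}(\ell_{s_0})$. Its total degree on $\nu^{-1}(\ell_s)$ is constant in $s$, hence zero. So $\nu^{-1}(\ell_{s_0})$ is reducible, with components of both signs.

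For general $s$, the curve $\nu^{-1}(\ell_s)$ is irreducible by Bertini's theorem and rational by Lemma~\ref{lem:orders}. Thus $(\Sigma,\nu^*\cO(1))$ is a surface of minimal degree. It has a reducible hyperplane section, so it is a rational normal scroll (possibly a cone) or the Veronese surface.

On a scroll, every reducible hyperplane section contains a ruling. Then the lines $\ell_{s_0}$ are images of rulings, so $D\cap\Pi$ is rational. This contradicts Lemma~\ref{lem:notrational}.

On the Veronese surface, $\nu$ is given by a net of conics. Being irrational, $D\cap\Pi$ is the whole discriminant cubic. A general singular conic then has a distinguished component, the one of positive degree. A general fiber of $\nu$ consists of four points, and we obtain a distinguished pair in each of the three partitions of these points into pairs. Three such pairs either share a point or omit a point. This gives a rational section of $\nu$, which is absurd.
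\end{proof}

\section{Positivity of Chern classes}\label{sec:pos}

In this section we bound the degree of the bundle of morphisms between adjacent families. Fix a good pencil. A point of $C$ gives a section $\ell\subset\tX$ of $p$ with $H\cdot\ell=0$. For a perfect complex $Y$ on $\tX$ of nonzero rank, put
\[
w(Y)=\mathrm{c}_1(Y)\cdot\ell/\rk Y .
\]
This number vanishes if $Y$ is pulled back from $X$. We write $\mathrm{sl}=\deg/\rk$ for the slope on $\PP^1$.

\begin{theorem}\label{thm:positivity}
Let $\delta,\delta'$ be adjacent lifted holes on a geodesic $\gamma$ with endpoints $a<b$, and let $\mu(\delta)<\mu(\delta')$. Assume that a point between them is joined to $\infty$ by a path in $\tH$ that projects to a simple path above $\gamma$ and ends as a vertical ray in the base sheet. Then
\[
\mathrm{sl}\bigl(\mathrm{R}p_*\mathrm{R}\cHom(\cE_\delta,\cE_{\delta'})\bigr)\ \ge\ w(\cE_{\delta'})-w(\cE_\delta)-\frac{\mu(\delta')-\mu(\delta)}{\sqrt3\,(b-a)} .
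\]
\end{theorem}

\subsection{A Hermitian form}

Let $\eps$ be the class of a fiber of $p$. The even real cohomology of $\tX$ is a free module over $\RR[\eps]/(\eps^2)$ with basis $1,H,H^2$. Its reduction modulo $\eps$ is identified with $V$ by the Mukai vector on a fiber. By Grothendieck--Riemann--Roch and relative Serre duality,
\[
h(Y,Y')=(1+\tfrac\eps2)\,\mathrm{ch}\bigl(\mathrm{R}p_*\mathrm{R}\cHom(Y,Y')\bigr)
\]
defines a Hermitian form on this module for the involution $\eps\mapsto-\eps$. It is antilinear in the first argument and reduces to $\chi$. Since $\chi$ is nondegenerate, we may identify the module isometrically with $V\oplus\eps V$, with $\chi$ extended sesquilinearly.

If $h(x,y)=h_0+\eps h_1$ with $h_0\ne0$, put
\[
\alpha(x,y)=h_1/h_0,\qquad c(x,y,z)=\alpha(x,y)+\alpha(y,z)+\alpha(z,x).
\]
The function $\alpha$ is antisymmetric, and the slope in Theorem~\ref{thm:positivity} equals $\alpha(\cE_\delta,\cE_{\delta'})-\frac12$. The function $c$ does not change when an argument is multiplied by a unit. It is an infinitesimal version of Cartan's angular invariant.

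An element $f\in G$ acts by $\pm(1+\eps A_f)\bar f$. Here $\bar f$ is the image of $f$ in $\Gamma\subset\mathrm{SO}(V)$, and $A$ is a cocycle with values in the self-adjoint operators on $V$. We use a superscript $0$ for traceless parts, and $W$ for the space of traceless self-adjoint operators. Let $\bd$ be the class of $\cE_\delta$, and let $\pi_\delta$ be the orthogonal projector onto $\delta$. Then
\begin{equation}\label{eq:twist}
T_\delta(x)=x-(1-\tfrac\eps2)h(\bd,x)\bd,\qquad\text{hence}\qquad A_{T_\delta^2}=-2\pi_\delta .
\end{equation}

\subsection{The Poincar\'e series}

Given a hole $\delta$, identify $\HH$ with the unit disc so that $\delta$ is $\zeta=0$. Isotropic rays of $V$ become points of the unit circle. Define a closed $W$-valued $1$-form $\omega_\delta$ on $\HH\setminus\delta$ by requiring that, for distinct isotropic rays $x,y$,
\begin{equation}\label{eq:omega}
\frac{\chi(x,\omega_\delta y)}{\chi(x,y)}=\frac1{3\pi}\Imag\left(\frac{(\zeta-x)^2(\zeta-y)^2}{(x-y)^2}\,\frac{d\zeta}{\zeta^3}\right).
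\end{equation}
To see that such a form exists, let $u(\zeta)\in V\otimes\CC$ be the quadratic parametrization of isotropic vectors, for which $\chi(u(\zeta),u(\zeta'))$ is a constant multiple of $(\zeta-\zeta')^2$. Then $\omega_\delta$ is the imaginary part of a multiple of $u(\zeta)\otimes u(\zeta)\,d\zeta/\zeta^3$. The definition is invariant under rotations of the disc.

Integrate \eqref{eq:omega} along a path from $x$ to $y$ that turns counterclockwise about $\delta$ by the angle $2\theta$. Moving the path to the unit circle gives
\begin{equation}\label{eq:period}
-\frac1{3\pi}\int_{-\theta}^{\theta}\frac{(\cos\varphi-\cos\theta)^2}{\sin^2\theta}\,d\varphi
=-\frac1\pi\Bigl(q(\theta)-\frac{2\theta}3\Bigr),
\end{equation}
where
\[
q(\theta)=\frac{\theta-\sin\theta\cos\theta}{\sin^2\theta}=-\frac{d}{d\theta}(\theta\cot\theta).
\]
A full turn adds $\frac23-\sin^{-2}\theta$ to \eqref{eq:period}. On the other hand, $\chi(x,\pi_\delta y)/\chi(x,y)=\frac12\sin^{-2}\theta$. So the integral of $\omega_\delta$ around $\delta$ is $-2\pi_\delta^0$.

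Each $\tau\in\HH$ defines a Euclidean norm on $V$, obtained by changing the sign of $\chi$ on $\tau^\perp$. With respect to this norm and the hyperbolic metric, $|\omega_\delta(\tau)|$ is a constant times $\sinh^{-3}\mathrm{dist}(\tau,\delta)$. The holes are uniformly separated, so a ball of radius $\rho$ contains $O(e^\rho)$ of them. Hence $\sum_\delta|\omega_\delta(\tau)|$ is bounded on every set at positive distance from the holes. The series
\[
\omega=\sum_\delta\omega_\delta
\]
therefore defines a closed form on $\HH^\circ$. It is equivariant under every orientation-preserving isometry of $\HH$ that preserves the set of holes.

\begin{lemma}\label{lem:primitive}
The form $\omega$ has a primitive $\Phi\colon\tH\to W$ such that
\[
\Phi(f\tau)=A^0_f+\bar f\,\Phi(\tau)\bar f^{-1}\qquad\text{for all }f\in G .
\]
\end{lemma}

\begin{proof}
Any primitive defines a cocycle $A'_f=\Phi(f\tau)-\bar f\Phi(\tau)\bar f^{-1}$. We must show that $Q=A^0-A'$ is a coboundary. By \eqref{eq:twist} and the computation above, $Q$ vanishes on all $T_\delta^2$.

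For $f\in G$ with $\bar f\ne1$, let $v_f$ span the fixed line of $\bar f$. For a cocycle $Q$ put $I_f(Q)=\chi(v_f,Q_fv_f)$. This functional vanishes on coboundaries, and
\[
I_f(A')=\int_\tau^{f\tau}\chi(v_f,\omega v_f).
\]
We claim that $I_f(A^0)=I_f(A')=0$ for $f=T$, and for $f=T_FT$ with $F\in\{\cO,U,\mathrm{L}_\cO U\}$. In the last case $T_F=T_\cO T_UT_\cO^{-1}$.

For $f=T$ we have $v_f=\pt$. The class of $\cO_\ell$ is a $T$-invariant lift of $\pt$, so $I_T(A^0)=0$. Letting $\tau\to i\infty$ gives $I_T(A')=0$.

Let $f=T_FT$. Consider the real numerical classes $Y$ on $X$ with $\chi_X(F,Y)=0$. For such $Y$, the complex $\mathrm{R}p_*\mathrm{R}\cHom(F,Y(1))$ has degree $0$. Therefore
\[
f(Y)=Y(1)-\chi_X(F,Y(1))F,
\]
which is a class of the same kind. These classes form a real subspace that maps isomorphically onto $V$. So $f$ is conjugate to a real matrix, and its eigenvalues and determinant have no $\eps$-terms. This gives $I_f(A^0)=0$.

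The element $f$ is represented by a simple closed curve on the four-punctured sphere $\Gamma\backslash\HH^\circ$, with one hole and one cusp on each side. For the third choice of $F$, use the standard generators $T_F,T_\cO,T$. The sphere has a conformal involution $\iota$ exchanging the two holes and exchanging the two cusps. It preserves the isotopy class of every essential simple closed curve \cite[\S2.2]{FM}. It exchanges the two sides of our curve, so it reverses the orientation of that curve. Moreover, $\iota$ lifts to an isometry of $\HH$ preserving the holes. By equivariance of $\omega$ we get $I_f(A')=-I_f(A')$. The claim is proved.

The group $H^1(\langle T\rangle,W)$ is one-dimensional and is detected by $I_T$. So we may assume $Q_T=0$. Write $F$ also for the corresponding hole. Since $Q$ vanishes on $T_F^2$, we have
\[
Q_{T_F}=F\otimes u_F+u_F\otimes F\qquad\text{with }\chi(F,u_F)=0 .
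\]
Let $v=v_{T_FT}$. The vector $tv+v$ is a nonzero multiple of $F$, and $tv-v$ is a nonzero vector orthogonal to $F$ and $\pt$. Hence the equation $I_{T_FT}(Q)=0$ says that $u_F\in\langle F,\pt\rangle$.

Adding a multiple of the coboundary of $\pt\otimes\pt$, we keep $Q_T=0$ and arrange $u_\cO=0$. For $F=\mathrm{L}_\cO U$ we then have $u_F=s_\cO u_U$. If $u_U\ne0$, it follows that $s_\cO\pt\in\langle F,\pt\rangle$. Then $\cO$ and $F$ have the same slope, which is false. So $Q$ vanishes on the generators of $G$.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:positivity}}]
Form an embedded tripod in $\HH^\circ$, centered at the given point $\tau_0$ between $\delta$ and $\delta'$. One leg is the given path to $\infty$. The other two run along $\gamma$ to $a$ and to $b$, passing just above each hole in a periodic way. We also write $a,b$ for isotropic vectors of positive rank representing these endpoints.

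\emph{Step 1: the ends of the tripod.} For $x\in\{a,b,\pt\}$, consider the line spanned by $(1+\eps\Phi(\tau))x$ as $\tau$ runs along the leg towards $x$. The norm of $x$ at $\tau$ decays exponentially. The norm of any fixed $u\in x^\perp$ stays bounded. Therefore
\begin{equation}\label{eq:conv}
\sum_\eta\int_{\mathrm{leg}}|\chi(u,\omega_\eta x)|<\infty\qquad\text{for }u\in x^\perp,
\end{equation}
where $\eta$ runs over all holes. So the three lines converge. Let $\ba,\bb,\bp$ span the limits.

Put $M=T_\delta T_{\delta'}$. The points $M^k\tau_0$ lie on the first two legs. By Lemma~\ref{lem:primitive}, $\ba$ and $\bb$ are the attracting and repelling eigenvectors of $M$.

Next, $\int_\tau^{\tau+1}\omega\,\pt\to0$ as $\tau\to i\infty$. So $\bp$ is fixed by $(1+\eps A_T^0)t$. We have $\det T=1+\eps$, because $H^3=\eps H^2$. Hence $T\bp=(1+\frac\eps3)\bp$. Up to a unit, this forces $\bp=[\cO_\ell]+\eps H/6n$. For every $Y$ of nonzero rank we obtain
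\begin{equation}\label{eq:ap}
\alpha(Y,\bp)=\mathrm{const}-w(Y)-\tfrac13\mu(Y).
\end{equation}

\emph{Step 2: positivity.} We have
\[
\alpha\bigl((1+\eps\Phi(\tau))x,(1+\eps\Phi(\tau'))y\bigr)=\int_\tau^{\tau'}\frac{\chi(x,\omega y)}{\chi(x,y)} .
\]
Sum this over the three cyclically ordered pairs of ends. On the leg towards $x$, the two integrands combine to $\pm\chi(u,\omega x)$, where $u=y/\chi(x,y)-z/\chi(x,z)$ and $y,z$ are the other ends. Since $u\in x^\perp$, the estimate \eqref{eq:conv} allows us to compute $c(\ba,\bb,\bp)$ one hole at a time.

The points $a,b,\infty$ are in counterclockwise order, and each hole lies in one of the three sectors cut out by the tripod. So the three paths turn about the hole by angles $2\theta_1$, $2\theta_2$ and $-2(\theta_1+\theta_2)$, where $\theta_i>0$ and $\theta_1+\theta_2<\pi$. By \eqref{eq:period}, the hole contributes
\[
\tfrac1\pi\bigl(q(\theta_1+\theta_2)-q(\theta_1)-q(\theta_2)\bigr).
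\]
This is positive, because on $(-\pi,\pi)$ the function $q$ is an odd power series with positive coefficients. Hence
\begin{equation}\label{eq:cpos}
c(\ba,\bb,\bp)>0 .
\end{equation}

\emph{Step 3: from the endpoints to the holes.} Let $L$ be the distance from $\delta$ to $\delta'$. Rescale the classes $\bd,\bd'$ of the two families by units so that they have positive rank and $h(\bd,\bd')=2\cosh L$. Define isotropic vectors $\ba_0,\bb_0$ by
\[
\bd=e^{L/2}\ba_0+e^{-L/2}\bb_0,\qquad\bd'=e^{-L/2}\ba_0+e^{L/2}\bb_0 .
\]
Then $h(\ba_0,\bb_0)=1$, and \eqref{eq:twist} gives
\begin{align*}
M\ba_0&=(1-\eps)e^{2L}\ba_0-\eps\cosh L\,\bb_0,\\
M\bb_0&=(1-\eps)e^{-2L}\bb_0-\eps\cosh L\,\ba_0 .
\end{align*}
So we may take
\[
\ba=\ba_0-\frac{\eps\,\bb_0}{4\sinh L},\qquad\bb=\bb_0+\frac{\eps\,\ba_0}{4\sinh L}.
\]
Let $m=\rk\ba_0/\rk\bb_0+\rk\bb_0/\rk\ba_0$. A direct computation gives
\[
c(\ba,\bb,\bp)=c(\ba_0,\bb_0,\bp)-\frac m{4\sinh L},\qquad
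\varrho:=\frac{\mu(\delta')-\mu(\delta)}{b-a}=\frac{2\sinh L}{m+2\cosh L}.
\]
On real combinations of $\ba_0$ and $\bb_0$, the function $\alpha(-,\bp)$ is an affine function of the slope. Thus $c(\bd,\bd',\bp)=\varrho\,c(\ba_0,\bb_0,\bp)$. Combining these formulas, we find
\[
c(\bd,\bd',\bp)-\tfrac12=\varrho\bigl(c(\ba,\bb,\bp)-\tfrac12\coth L\bigr)\ge-\varrho/\sqrt3 .
\]
The inequality follows from \eqref{eq:cpos} and from $\cosh L\ge2$. Finally, the slope in the theorem equals
\[
c(\bd,\bd',\bp)-\tfrac12+\alpha(\cE_\delta,\bp)-\alpha(\cE_{\delta'},\bp),
\]
and \eqref{eq:ap} completes the proof.
\end{proof}

\section{Exceptional bundles on Fano threefolds}

In this section we prove Theorems~\ref{thm:intro-empty} and~\ref{thm:main}. Let $E$ be an exceptional bundle of rank $r$ with hole $e$. Define a linear form on $N$ by
\[
\psi(v)=nr\,r_v(\mu(e)-\mu(v))-\chi(v,e).
\]
Then $\psi(e)=\psi(e(-1))=-2$ and $\psi(\pt)=-r$. For a hole $\delta$ with $x=\mu(e)-\mu(\delta)$, formulas \eqref{eq:chi} and \eqref{eq:cong} give
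\begin{equation}\label{eq:psi}
\psi(\delta)=nrr_\delta\,x(1-x)-\frac r{r_\delta}-\frac{r_\delta}r,\qquad|\psi(\delta)|\ge2 .
\end{equation}
If $0<x<1$, then $\delta$ lies in $\Delta(e(-1),e)$ if and only if $\psi(\delta)\le-2r_\delta/r$. In that case $r_\delta<r$, so the inequality is strict and $\delta$ is an interior point.

\subsection{The triangle is empty}

\begin{theorem}\label{thm:empty}
The triangle $\Delta(e(-1),e)$ is empty.
\end{theorem}

\begin{proof}
Exceptional bundles deform with $X$, and the assertion concerns only $e$. So we may assume that $X$ is general. By Theorem~\ref{thm:fibers}, we may identify $E$ with $\cE_e$ on $\tX$. Suppose that the triangle is not empty. We will construct a nonzero element of $\Ext^1_{\tX}(E,E(-1))=\Ext^2_X(E,E)^\vee=0$.

\emph{Step 1: the first wall.} The triangle contains finitely many holes. Consider the geodesics joining an interior hole to $e$ or to $e(-1)$. Choose one, $\gamma$, that makes the smallest angle with the vertical at that vertex. Replacing $E$ by its dual if necessary, we may assume that the vertex is $e$.

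No hole of the triangle lies above $\gamma$, or above the mirror image of $\gamma$ in the middle vertical line. Over the open left half of the triangle, $\gamma$ lies above its mirror image, so it carries no holes there.

Let $P$ be the point of $\gamma$ above $e(-1)$, taken in the base sheet. Let $\kappa$ and $\delta$ be the lifted holes on $\gamma$ visible from $P$, to the left and to the right. The lift of $\delta$ is the vertical one, and $x=\mu(e)-\mu(\delta)$ lies in $(0,\frac12]$. Since $\delta$ is in the triangle, $x(1-x)<1/(nr_\delta^2)$. Hence
\begin{equation}\label{eq:close}
0<\mu(e)-\mu(\delta)<1/r_\delta^2 .
\end{equation}

\emph{Step 2: the destabilizing quotient.} Normalize $E_\kappa$ to have phase in $(-1,0)$ at $P$. By Lemma~\ref{lem:kron}, on every fiber $E$ is an extension of $E_\kappa[1]^{\oplus a}$ by $E_\delta^{\oplus b}$, where $a,b>0$ do not depend on the fiber. So there are bundles $\cA,\cB$ on $\PP^1$ of ranks $a,b$ and a triangle
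\[
\cE_\delta\otimes p^*\cB\to E\to\cE_\kappa\otimes p^*\cA[1].
\]

Let $S$ be a fiber with $\Pic(S)=\ZZ H$, and consider a nonzero map $E_\delta\to E|_S$. The saturation of its image has rank at most $r_\delta$ and slope between $\mu(\delta)$ and $\mu(e)$. By \eqref{eq:close}, it has slope $\mu(\delta)$, and therefore rank $r_\delta$. So the map is an embedding of vector bundles outside a finite set.

Consequently, for a line bundle summand $\cO(j)\subset\cB$ and a general section $\ell$, the map $\cE_\delta|_\ell\otimes\cO(j)\to E|_\ell=\cO^{\oplus r}$ is injective. Thus $w(\cE_\delta)+\mathrm{sl}(\cB)\le0$. Comparing first Chern classes in the triangle gives $w(\cE_\kappa)+\mathrm{sl}(\cA)\le0$. Projecting onto a summand of $\cA$ of lowest degree, we obtain
\begin{equation}\label{eq:quot}
E\to\cE_\kappa\otimes p^*\cO(k)[1]\qquad\text{with}\quad k\le-w(\cE_\kappa).
\end{equation}
Since $\Hom_S(E_\delta,E(-1))=0$, this morphism induces an injection
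\begin{equation}\label{eq:inj}
\Hom_S(E_\kappa,E(-1))\hookrightarrow\Ext^1_S(E,E(-1)).
\end{equation}

\emph{Step 3: a convex chain.} Consider the compact triangle with vertices $\kappa,P,e(-1)$. Its two sides at $P$ have no holes in their interiors. Take the convex hull of the holes in this triangle. Let
\[
\kappa=\delta_0,\ \delta_1,\ \dots,\ \delta_m=e(-1)
\]
be, in order, all the holes on the part of its boundary facing $P$. Lift them so that they are visible from $P$, and normalize $E_i=E_{\delta_i}$ to have phase in $(-1,0]$ at $P$. Then $E_0=E_\kappa$ and $E_m=E(-1)$.

The geodesic through $\delta_i$ and $\delta_{i+1}$ meets the vertical side, and $P$ lies above it. Both $\kappa$ and $e(-1)$ lie on or below it. So the slopes $\mu(\delta_i)$ increase, and each of these geodesics has diameter greater than $\mu(\delta_m)-\mu(\delta_0)$.

Between $\delta_i$ and $\delta_{i+1}$, the objects $E_i[1]$ and $E_{i+1}$ are stable of the same phase on every fiber. Hence $\mathrm{R}p_*\mathrm{R}\cHom(\cE_{\delta_i},\cE_{\delta_{i+1}})$ is a vector bundle in degree $0$. Choose a summand $\cO(k_i)$ of highest degree. Theorem~\ref{thm:positivity} applies, with the path that goes straight to $P$ and then vertically. Summing over $i$ gives
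\[
\sum_ik_i\ge-w(\cE_\kappa)-1/\sqrt3>k-1 .
\]
Thus $\sum k_i\ge k$. The composition along the chain therefore defines a morphism $\cE_\kappa\otimes p^*\cO(k)\to E(-1)$ on $\tX$. It can be chosen to restrict on $S$ to a composition of nonzero maps $f_i\colon E_i\to E_{i+1}$. By \eqref{eq:quot} and \eqref{eq:inj}, it remains to prove that this composition is nonzero.

\emph{Step 4: the composition does not vanish.} For a map $f\colon Y\to Y'$, composition with $f$ is injective on $\Hom(Y'',Y)$ whenever $\Hom(Y''[1],\Cone f)=0$. We use this twice.

First, suppose that $\delta_j,\dots,\delta_{i+1}$ lie on one geodesic. Work just above the segment from $\delta_i$ to $\delta_{i+1}$. The object $\Cone f_i$ is a nonsplit extension of $E_i[1]$ by $E_{i+1}$, so it is stable there. By Lemma~\ref{lem:kron}, $E_j[1]$ is stable and has more factors $E_i[1]$ than $E_{i+1}$. So its phase is greater, and $\Hom(E_j[1],\Cone f_i)=0$. By induction, the composition along each straight side of the chain is nonzero.

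Second, let $\delta_i$ be a corner of the chain, and let $f\colon E_i\to E_j$ be the composition along the following side. Move each corner slightly towards $P$. We get a polygonal path in $\tH$ that starts at $\delta_0$ and turns clockwise. Let $\tau$ be its vertex near $\delta_i$. Let $\phi_-$ be the phase of the incoming direction at $\tau$, and let $\phi_+$ be the phase of $E_j$ at $\tau$. As the displacement tends to zero, $\phi_--\phi_+$ tends to a positive limit. By \eqref{eq:wall} we have $E_0[1]\in\cP_\tau(\ge\phi_-)$, because each clockwise turn decreases the phase of the direction.

At $\tau$, the phase of $E_i[1]$ lies in $(\phi_+,\phi_++1)$ and stays away from both ends of this interval. Let $Y$ be a stable subobject of maximal phase of $\Cone f$ in the heart $\cP_\tau[\phi_+,\phi_++1)$. Its phase is at most that of $E_i[1]$, and
\[
0\le\Imag\bigl(e^{-i\pi\phi_+}Z_\tau(Y)\bigr)\le|Z_\tau(\delta_i)| .
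\]
The right side tends to zero. Since $f\ne0$, the object $Y$ is not $E_i[1]$, so its mass is bounded below. Hence its phase tends to $\phi_+$, and $\Hom(E_0[1],\Cone f)=0$. By induction over the corners, $f_{m-1}\cdots f_0\ne0$.
\end{proof}

From now on $X$ is arbitrary and $S\in|H|$ is very general. For a reflexive sheaf $A$ on $X$ that is locally free along $S$, the restriction sequence and the Enriques--Severi--Zariski lemma give
\begin{equation}\label{eq:lift}
H^1(S,A(-k))=0\ \text{ for all }k\ge0\quad\Longrightarrow\quad H^1(X,A)=0 .
\end{equation}

\begin{corollary}\label{cor:slope}
Parts \textup{(b)} and \textup{(c)} of Theorem~\textup{\ref{thm:main}} hold.
\end{corollary}

\begin{proof}
For $k\ge1$, the triangle $\Delta(e(-k),e)$ lies in a union of translates of $\Delta(e(-1),e)$ and misses the intermediate vertices. So it is empty. By Corollary~\ref{cor:basic}, $\Ext^1_S(E,E(k))=0$ for all $k$. Now (b) follows from \eqref{eq:lift} and Serre duality.

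If $E'$ is exceptional of the same slope, then $E|_S\cong E'|_S$. This isomorphism lifts to $X$ by \eqref{eq:lift}, and the lift has constant nonzero determinant.
\end{proof}

\subsection{A partner of smaller rank}

\begin{lemma}\label{lem:constr}
A constructible pair consists of vector bundles whose holes form a fundamental pair.
\end{lemma}

\begin{proof}
We argue by induction, using Lemma~\ref{lem:fund}. Rotations are clear, and the inverse of mutation is handled by dualizing. Let $(F,F')$ satisfy the conclusion. Since $\Ext^\bullet(F,F'(-1))=0$, we have
\[
\Ext^\bullet_X(F,F')=\Ext_S^\bullet(F,F')=\Hom_S(F,F').
\]
By Corollary~\ref{cor:basic}(c), the evaluation map is surjective on $S$. So its cokernel has finite length.

If the cokernel is nonzero, restrict $\mathrm{L}_FF'$ to a smooth anticanonical surface meeting its support, as in \cite[\S2]{Pol}. We get a spherical object whose top cohomology sheaf is nonzero and of finite length. This is impossible, because the cohomology sheaves of a spherical object are rigid.
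\end{proof}

\begin{proposition}\label{prop:partner}
If $r\ge4$, there is an exceptional bundle $F$ on $X$, with hole $\delta$, such that
\[
\rk F<r,\qquad\psi(\delta)>0,\qquad\Ext^\bullet(E,F)=0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the hole $\delta$.} By Theorem~\ref{thm:empty} and \eqref{eq:psi},
\begin{equation}\label{eq:low}
\psi(\eta)>0\quad\text{for every hole $\eta$ with $r_\eta<r$ and $\mu(e)-1<\mu(\eta)<\mu(e)$.}
\end{equation}
Conversely, $\psi(\eta)>0$ forces $\mu(\eta)$ into this interval. The line bundle with slope in this interval has $0<\psi<r(\frac n4-1)$.

Choose a hole $\delta$ with the least positive value of $\psi$, and of least rank among such holes. The form $\psi$ is invariant under $s_et$. Applying $(s_et)^{\pm1}$ to $\delta$ and using minimality of the rank, we get
\[
2r_\delta\le r\chi(\delta,e),\qquad2r_\delta\le r\chi(\delta,e(-1)).
\]

Suppose $r_\delta\ge r$. By symmetry we may assume $x=\mu(e)-\mu(\delta)\le\frac12$. Put $D=rr_\delta x$. By \eqref{eq:chi},
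\[
nD^2=\chi(\delta,e)rr_\delta-r^2-r_\delta^2 .
\]
The inequalities above and $\chi(\delta,e)\ge4$ give $nD^2\ge r_\delta^2-r^2$ and $nD^2\ge2r^2$. So $r_\delta^2\le\frac32nD^2$, and
\[
\psi(\delta)\ge\frac{nD}2-1-\frac Dr\sqrt{\frac{3n}2}\ge r\sqrt{\frac n2}-1-\sqrt3>r\Bigl(\frac n4-1\Bigr).
\]
The last inequality holds for $n\in\{6,8,9\}$ and $r\ge4$. This contradicts the choice of $\delta$. Hence $r_\delta<r$.

Put $\kappa=s_e(\delta(1))$, so that $\psi(\kappa)=\psi(\delta)$. With $x=\mu(e)-\mu(\delta)$ we compute
\[
r_\delta r_\kappa(\mu(\kappa)-\mu(\delta))=r^2x+r_\delta^2(1-x)\bigl(nr^2x(1-x)-1\bigr).
\]
This is positive because $\psi(\delta)>0$. Also $r_\kappa\ge4r-r_\delta>3r_\delta$, so
\[
0<\mu(e)-\mu(\kappa)=r_\delta(1-x)/r_\kappa<\tfrac13 .
\]

\emph{Step 2: empty triangles.} We claim that $\Delta(\eta_1,\eta_2)$ is empty for any two distinct $\eta_1,\eta_2\in\{e(-1),\delta,\kappa,e\}$. Another hole in this triangle would have the form
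\[
\eta=a_1\eta_1+a_2\eta_2+b\,\pt,\qquad a_i>0,\quad b\ge0 .
\]
Pairing with $\eta$ gives $2>2(a_1+a_2)+br_\eta$. In particular $a_1+a_2<1$, so $\psi(\eta)<\psi(\delta)$. By the choice of $\delta$ and by \eqref{eq:psi},
\[
-2\ge\psi(\eta)\ge-2(a_1+a_2)-br .
\]
Together these inequalities give $br_\eta<br$. This contradicts \eqref{eq:low} and proves the claim.

For $k\ge1$, the triangles
\[
\Delta(\delta(-k),\delta),\quad\Delta(\delta(-k),e),\quad\Delta(e(-k),\delta),\quad\Delta(\delta(-1),\kappa)
\]
are empty too. By the claim, it suffices to check that their lower sides pass strictly above all intermediate holes $e(-j)$. For the first three this follows from $r_\delta<r$. For the last one, the squared height of the lower side above $e(-1)$ is at least
\[
x\bigl(1-\mu(e)+\mu(\kappa)\bigr)>\frac2{3r^2}>\frac1{nr^2},
\]
since $x\ge1/(rr_\delta)$. By Corollary~\ref{cor:basic}, all the corresponding groups $\Ext^1$ vanish.

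\emph{Step 3: extension to $X$.} Let $i\colon S\to X$ be the embedding, and set
\[
Y=\Ker\bigl(\Hom_S(E,E_\delta(1))\otimes E\to i_*E_\delta(1)\bigr).
\]
By Corollary~\ref{cor:basic}(c) the map is surjective. So $Y$ is a vector bundle, and $Y|_S$ is an extension of $E_\kappa$ by $E_\delta$. By Step~2 the extension splits and is rigid. Hence $Y$ restricts to $E_\delta\oplus E_\kappa$ on a general member of $|H|$, with maximal destabilizing subsheaf $E_\kappa$.

The relative tangent bundle of the universal divisor over $X$ restricts on $S$ to
\[
M_S=\Ker\bigl(H^0(\cO_S(1))\otimes\cO_S\to\cO_S(1)\bigr).
\]
We have $\Hom(E_\kappa\otimes M_S,E_\delta)\subset\Ext^1(E_\kappa,E_\delta(-1))=0$. By the descent argument of Grauert and M\"ulich \cite[\S3.1]{HL}, the destabilizing subsheaf comes from a subsheaf of $Y$ on $X$. Let $F$ be the reflexive hull of the quotient. Replacing $S$ by another very general member, we may assume that $F$ is locally free along $S$ and $F|_S\cong E_\delta$.

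By Step~2, $H^1(S,\cEnd(F)(k))=0$ for all $k$. By \eqref{eq:lift} and Serre vanishing, all twists of $\cEnd(F)$ have $H^1=H^2=0$. So $\cEnd(F)$ is locally free, and therefore so is $F$ \cite[Theorem~4.4]{AG}. The bundle $F$ is stable, hence exceptional.

Finally, Step~2 and \eqref{eq:lift} give $\Ext^1(E,F)=0$ and $\Ext^2(E,F)=\Ext^1(F,E(-1))^\vee=0$. The groups $\Hom(E,F)$ and $\Ext^3(E,F)$ vanish by stability.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
We use induction on $r$. If $r\le3$, then $r\mid nd^2+1$ shows that $E$ has the slope of a twist of $\cO$, $U$ or $\mathrm{L}_\cO U$. We conclude by Corollary~\ref{cor:slope}.

Let $r\ge4$, and take $F$ and $\delta$ from Proposition~\ref{prop:partner}. By induction and rotation, there is a constructible pair $(F,F_0)$. Iterating the two operations and their inverses, we obtain constructible pairs $(F,F_k)$ for $k\in\ZZ$. By Lemma~\ref{lem:constr} there are exact sequences
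\begin{equation}\label{eq:helix}
0\to F_{k+1}(-1)\to\Hom(F,F_k)\otimes F\to F_k\to0 .
\end{equation}

The holes of the $F_k$ form an orbit of the hyperbolic element $ts_\delta$. Its repelling and attracting fixed points are $\mu(\delta)+x_-$ and $\mu(\delta)+x_+$, where $x_-<x_+$ are the roots of $nr_\delta^2x(1-x)=1$. Since $\psi(\delta)>0$, formula \eqref{eq:psi} shows that $\mu(E)$ lies strictly between these fixed points. So for some $k$ we have
\[
\mu(F_k)\le\mu(E)<\mu(F_{k+1}).
\]

Suppose that the first inequality is strict. Then $\Hom(E,F_k)=0$. By \eqref{eq:helix} and $\Ext^\bullet(E,F)=0$,
\[
\Ext^2(E,F_k)=\Ext^3(E,F_{k+1}(-1))=\Hom(F_{k+1},E)^\vee=0 .
\]
Hence $m=\chi_X(E,F_k)\le0$, and $\chi_X(F_k,E)=\chi(F_k|_S,E|_S)-m>0$.

The class $v=[E]-m[F_k]$ satisfies $\chi_X(v,F)=\chi_X(v,F_k)=0$. So it comes from the orthogonal complement of $(F,F_k)$, which is equivalent to $\Db(B)$. As $B$ has positive genus, $\chi_X(v,v)\le0$. But
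\[
\chi_X(v,v)=1-m\,\chi_X(F_k,E)\ge1 .
\]
This contradiction shows that $\mu(E)=\mu(F_k)$. Thus $E\cong F_k$ by Corollary~\ref{cor:slope}.

Part (a) follows by rotation, and parts (b) and (c) are Corollary~\ref{cor:slope}.
\end{proof}

\end{document}
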